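\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Pol}{Pol}

\title{Large $N$ Limit of the Spherical Integral with Complex Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the free energy of the Harish-Chandra--Itzykson--Zuber integral has a large $N$ limit for full rank matrices with arbitrary bounded complex spectra, at every coupling. The limit is taken after an arbitrarily small random displacement of the eigenvalues, without which it can fail to exist. For independent eigenvalues whose laws have continuous logarithmic potentials, no displacement is needed. The limit is expressed through harmonic families of filtrations, or equivalently through abelian integrals on algebraic curves. As an application, we show that the oscillatory integral of two Hermitian matrices with bounded spectral densities always has a phase transition. We find the critical coupling and the free energy beyond it.
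\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the spherical integral
\[
I_N(A,B)=\int\exp\{N\Tr(AU^*BU)\}\,dm_N(U),
\]
where $m_N$ is the Haar measure on $U(N)$ and $A,B$ are \emph{complex} $N\times N$ matrices, subject to no assumption of small rank or small norm. The integral depends only on the eigenvalues $a,b\in\C^N$ of $A,B$. By \cite{HC,IZ},
\begin{equation}\label{hciz}
I_N(a,b)=\prod_{j=0}^{N-1}\frac{j!}{N^j}\cdot\frac{\det(e^{Na_ib_j})}{\Delta(a)\Delta(b)},\qquad \Delta(a)=\prod_{i<j}(a_j-a_i).
\end{equation}
We study the free energy and its smoothed version,
\[
F_N(a,b)=\frac1{N^2}\log|I_N(a,b)|,\qquad F_N^\rho(a,b)=\E\,F_N(a+\rho\xi,b+\rho\xi'),
\]
where the $2N$ entries of $\xi,\xi'$ are independent and uniform on the unit circle. Our main result is the following.

\begin{theorem*}
Let $\mu,\nu$ be compactly supported probability measures on $\C$. There is a number $F(\mu,\nu)\in[-\infty,\infty)$ with the following properties.
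\begin{enumerate}
\item[(i)] If $a^N,b^N\in\C^N$ have uniformly bounded entries and their empirical measures converge to $\mu,\nu$, then $\limsup_N F_N(a^N,b^N)\le F(\mu,\nu)$, and
\[
\lim_{\rho\to0}\liminf_{N\to\infty}F_N^\rho(a^N,b^N)=\lim_{\rho\to0}\limsup_{N\to\infty}F_N^\rho(a^N,b^N)=F(\mu,\nu).
\]
\item[(ii)] Suppose that $\mu,\nu$ have continuous logarithmic potentials, for example bounded densities in the plane or on a line. Then $F(\mu,\nu)$ is finite. If the $a_i$ and $b_j$ are all independent, with laws $\mu$ and $\nu$, then $F_N(a,b)\to F(\mu,\nu)$ in $L^1$.
\item[(iii)] $F(\mu,\nu)=\limsup F_\kappa(\mu',\nu')$, where $F_\kappa$ is given by \eqref{Fkappa} below. The upper limit is taken as $\kappa\to\infty$ and $(\mu',\nu')\to(\mu,\nu)$, through generic pairs of finitely supported measures in any fixed, sufficiently large disc.
\end{enumerate}
\end{theorem*}

Some randomness is unavoidable. If $a_j=4\pi\mathrm ij/N$ and $b_j=j/N$, the determinant in \eqref{hciz} vanishes for even $N$ and has modulus $N^{N/2}$ for odd $N$. Tate and Zelditch \cite{TZ} found a related failure for characters. The theorem says that such cancellations are exceptional, and that they can only lower the free energy.

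When $A$ has rank one, the spherical integral is a finite dimensional version of the $R$-transform. Guionnet and Ma\"ida \cite{GuMa} found its limit for real and for small complex couplings, and Huang \cite{Hu} obtained the full expansion for small real couplings. For Hermitian matrices of full rank, the limit was predicted by Matytsin \cite{Ma} and established by Guionnet and Zeitouni \cite{GZ}; see \cite{MM} for its computation. Their proof uses large deviations, and needs a positive integrand. For real measures as in (ii), our $F$ is necessarily their limit.

Many uses of the integral require complex arguments. For Hermitian $A,B$, the function $I_N(\mathrm iA,B)$ is the Fourier transform of the law of $U^*BU$. Up to an explicit factor, it also gives the characters of $U(N)$ on the group itself, which is how it enters two dimensional Yang--Mills theory \cite{GrMa}. For complex matrices of small norm, the asymptotics were conjectured by Goulden, Guay-Paquet and Novak \cite{GGN} and obtained by Novak \cite{No}. Belinschi, Guionnet and Huang \cite{BGH} point to the lack of asymptotics beyond small norms as the obstacle to a Fourier approach to sums of random matrices. To our knowledge, even the existence of a limit for general complex spectra was open.

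Beyond small couplings, the limit cannot be obtained by analytic continuation. For real $\mu,\nu$ with bounded densities, Theorem \ref{osc} shows that the free energy of $I_N(\mathrm itA,B)$ is singular at
\begin{equation}\label{tc}
t_c=2\pi\sup_{I,J}\frac{\mu(I)+\nu(J)-1}{|I|\,|J|},
\end{equation}
where $I,J$ are finite unions of bounded intervals, and gives it in closed form for $t\ge t_c$. We treat only the leading order, and only the unitary group.

The proof has two parts. For spectra with finitely many distinct values, we replace the exponential by a polynomial kernel and arrive at a Hermite--Pad\'e problem. As in Nuttall's work \cite{Nu}, its solutions satisfy a differential equation of bounded order. Every subsequential limit defines a harmonic map to a Euclidean building. This way of reading WKB asymptotics is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, building on Parreau \cite{Pa}. We prove that the harmonic map is unique, which forces convergence without any knowledge of the Stokes geometry. In the second part we merge the eigenvalues of a general spectrum into finitely many atoms at a small cost. This rests on a theorem of Karp and Purbhoo \cite{KP} about Wronskians.

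\textbf{Organization of the Paper.} Section \ref{s2} fixes notation and defines $F_\kappa$. Section \ref{s3} treats finitely supported measures, and Section \ref{s4} proves the main theorem. Section \ref{s5} contains the application to oscillatory integrals. Three auxiliary lemmas are in the Appendix.

\section{Some Notations}\label{s2}

$D_R$ is the closed disc of radius $R$ about $0$. A \emph{configuration} is a pair $(a,b)\in\C^N\times\C^N$. It is \emph{$\eps$-close} to $(\mu,\nu)$ if the Wasserstein-$1$ distances from its two empirical measures to $\mu$ and $\nu$ have sum at most $\eps$. Put $\Sigma(\mu)=\iint\log|x-y|\,d\mu(x)d\mu(y)$. Truncating the logarithm shows that, for bounded $a^N$ with empirical measures tending to $\mu$,
\begin{equation}\label{usc}
\limsup_N N^{-2}\log|\Delta(a^N)|\le\tfrac12\Sigma(\mu).
\end{equation}
$\Pol_d$ is the space of polynomials of degree at most $d$, with the $\ell^2$ norm of the coefficients. $\Wr$ denotes the Wronskian.

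For an integer $\kappa\ge2$ and for $\kappa=\infty$, define
\[
K_\kappa(x,y)=\Big(1+\frac{xy}\kappa\Big)^{\kappa N},\qquad K_\infty(x,y)=e^{Nxy},\qquad
\tau^\kappa(a,b)=\frac{\det(K_\kappa(a_i,b_j))}{\Delta(a)\Delta(b)}.
\]
Each $\tau^\kappa$ is entire. By \eqref{hciz} and Stirling's formula, $N^{-2}\log|\tau^\infty|=F_N+\frac34+o(1)$.

A pair of probability measures $\mu=\sum_{k=1}^pm_k\delta_{\alpha_k}$, $\nu=\sum_{l=1}^qn_l\delta_{\beta_l}$, each with distinct atoms of positive mass, is \emph{generic} if all $\beta_l\ne0$ and no nonempty proper partial sum of the $n_l$ is a partial sum of the $m_k$. Such pairs are dense. For an integer $\kappa\ge2$ larger than all $|\alpha_k\beta_l|$, we attach to the pair $s=p+q$ distinct points, with weights and vectors in $\C^q$:
\[
(z_k,w_k,v_k)=(\alpha_k,\;m_k,\;e_1+\dots+e_q),\qquad
(z_{p+l},w_{p+l},v_{p+l})=(-\kappa/\beta_l,\;\kappa-n_l,\;e_l).
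\]
Note that $\sum_jw_j=q\kappa$.

Let $L\supset\C$ be a field with a non-archimedean absolute value $|\cdot|_L$ that equals $1$ on $\C\setminus\{0\}$. The main case is $L=\C$. A \emph{harmonic family} over $L$ consists of functions $u_x:L^q\to[-\infty,\infty)$, for $x$ outside a finite set $E\subset\C$, of the following local form. Near each point there are a basis $\eta_1,\dots,\eta_q$ of $L^q$, called a \emph{frame}, and harmonic functions $\lambda_1,\dots,\lambda_q$, such that
\begin{equation}\label{frame}
u_x\Big(\sum_ic_i\eta_i\Big)=\max_i\big(\log|c_i|_L+\lambda_i(x)\big).
\end{equation}
Over $\C$, each $u_x$ is simply a filtration of $\C^q$ with jumps at the $\lambda_i(x)$. The trace $\tr u_x=\sum_i\lambda_i(x)-\log|\det\eta|_L$ does not depend on the frame. We call the family \emph{admissible} if, uniformly in $\xi\ne0$,
\begin{equation}\label{adm}
u_x(\xi)=O(1)+\begin{cases}
\max\big(\log|c_1|_L,\dots,\log|c_{q-1}|_L,\ \log|c_q|_L+w_j\log|x-z_j|\big)&\text{near }z_j,\\
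\max_i\log|c_i|_L+\kappa\log|x|&\text{near }\infty,\\
\max_i\log|c_i|_L&\text{near other points.}
\end{cases}
\end{equation}
Here the $c_i$ are the coordinates of $\xi$ in a basis of $\C^q$, whose last vector in the first line is $v_j$. These conditions amount to bounds on the entries of the change of basis matrices and their inverses, so they persist when $L$ is enlarged.

Proposition \ref{harm} shows that there is exactly one admissible harmonic family $u$ over $\C$ with
\begin{equation}\label{trace}
\tr u_x=\sum_jw_j\log|x-z_j|.
\end{equation}
Near $z_j$ the lowest step of $u_x$ is $\C v_j$, so every frame contains a multiple of $v_j$. Thus $u_x(v_j)-w_j\log|x-z_j|$ is bounded and harmonic in a punctured disc. Let $\varphi_j$ be its value at $z_j$. With $H_\kappa(t)=\kappa\log\kappa-t\log t-(\kappa-t)\log(\kappa-t)$, we set
\begin{align}
F_\kappa(\mu,\nu)={}&\frac12\sum_{j=1}^sw_j\varphi_j-\sum_{k<k'}m_km_{k'}\log|z_k-z_{k'}|-\sum_{l<l'}n_ln_{l'}\log|z_{p+l}-z_{p+l'}|\notag\\
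&+\sum_{l=1}^q\Big(\int_0^{n_l}H_\kappa(t)\,dt-(\kappa-1)n_l\log|z_{p+l}|\Big)-\frac12\log\kappa-\frac34.\label{Fkappa}
\end{align}

\begin{remark}
The proof will show that the functions $y_i=2\partial\lambda_i$ are the branches of an irreducible algebraic curve of degree $q$ in $y$. The differential $y\,dx$ has a single pole above $z_j$, with residue $w_j$, and $\operatorname{Re}\int y\,dx$ is single valued. So this is a Boutroux curve in the sense of \cite{Be}, and $\varphi_j$ is the finite part of $\operatorname{Re}\int y\,dx$ at that pole.
\end{remark}

\section{Atomic Case}\label{s3}

In this section a generic pair $(\mu,\nu)$ and a finite $\kappa$ are fixed as in Section \ref{s2}.

\begin{theorem}\label{atomic}
Let $a^N$ take values $\alpha_k^N\to\alpha_k$ with multiplicities $M_k=m_kN+O(1)$, and let $b^N$ take values $\beta^N_l\to\beta_l$ with multiplicities $N_l=n_lN+O(1)$. Then
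\[
\limsup_N N^{-2}\log|\tau^\kappa(a^N,b^N)|\le F_\kappa(\mu,\nu)+\tfrac34\le\liminf_N N^{-2}\log|\tau^\kappa(\tilde a^N,b^N)|
\]
for some $\tilde a^N$ obtained from $a^N$ by moving a bounded number of entries to the unit circle.
\end{theorem}

\subsection{An Inequality for Wronskians}

\begin{lemma}\label{wr}
Let $g_1,\dots,g_m\in\Pol_d$ be linearly independent, and expand
\[
T(x_1,\dots,x_m)=\frac{\det(g_j(x_i))}{\Delta(x)}=\sum_\lambda c_\lambda s_\lambda(x_1,\dots,x_m)
\]
in Schur polynomials. Then for all $\delta,\rho>0$,
\[
\sum_\lambda|c_\lambda|\,s_\lambda(\delta,\dots,\delta)\le2^{d+1}\Big(1+\frac\delta\rho\Big)^{md}\exp\int_0^{2\pi}\log|T(\rho e^{\mathrm i\theta},\dots,\rho e^{\mathrm i\theta})|\,\frac{d\theta}{2\pi}.
\]
\end{lemma}

\begin{proof}
We have $T(x,\dots,x)=\Wr(g_1,\dots,g_m)/\prod_{i<m}i!=c\prod_{i=1}^n(x+\zeta_i)$ with $n\le md$. The $c_\lambda$ are the Pl\"ucker coordinates of $g_1\wedge\dots\wedge g_m$ in the monomial basis. We use the theorem of Karp and Purbhoo \cite[Theorem 1.3]{KP}, which builds on Mukhin, Tarasov and Varchenko \cite{MTV}. In our normalization it states that $c_\lambda s_\lambda(1,\dots,1)/c$ is an eigenvalue of
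\[
\sum_{X\subset\{1,\dots,n\},\ |X|=|\lambda|}P_\lambda^X\prod_{i\notin X}\zeta_i,\qquad
P^X_\lambda=\frac{\chi^\lambda(1)}{|\lambda|!}\sum_{\pi\in S_X}\chi^\lambda(\pi)\pi,
\]
acting in a representation of the symmetric group $S_n$. Here $\chi^\lambda$ is the irreducible character, so each $P_\lambda^X$ is an orthogonal projection. Hence $|c_\lambda|s_\lambda(\delta,\dots,\delta)\le|c|\prod_i(|\zeta_i|+\delta)$. There are at most $2^{d+1}$ partitions, and $|\zeta_i|+\delta\le(1+\delta/\rho)\max(|\zeta_i|,\rho)$. Jensen's formula finishes the proof.
\end{proof}

Taking $\delta=\rho=1$, we get for bounded $m$ and $d=O(N)$ that
\begin{equation}\label{wedge}
\|g_1\wedge\dots\wedge g_m\|\le e^{O(N)}\|\Wr(g_1,\dots,g_m)\|.
\end{equation}

\subsection{Asymptotics of Hermite--Pad\'e Forms}

Consider integers $d=\kappa N+O(1)$ and $W_j=w_jN+O(1)$, and points $z_j^N\to z_j$. For $f\in\Pol_d^q$ and $\xi\in\C^q$ write $\xi\cdot f=\sum_l\xi_lf_l$, and put $f_0=f_1+\dots+f_q$. Let $Jf$ be the list, over all $j$, of the first $W_j$ Taylor coefficients of $v_j\cdot f$ at $z_j^N$. Put
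\[
\cF(W,d)=\ker J,\qquad r=q(d+1)-\sum_jW_j .
\]
The \emph{defect} $r$ is bounded. We assume $r\ge1$, so that $\cF(W,d)\neq0$. For $f\in\cF(W,d)$, a count of degrees gives
\begin{equation}\label{RN}
\Wr(f_1,\dots,f_q)=R_N(x)\prod_j(x-z_j^N)^{W_j-q+1},\qquad\deg R_N\le r-1+s(q-1).
\end{equation}
Let $Y(x)$ be the matrix with entries $N^{-i}f_l^{(i)}(x)$, for $0\le i<q$ and $1\le l\le q$.

\begin{proposition}\label{harm}
There is a unique admissible harmonic family $u$ over $\C$ satisfying \eqref{trace}, up to the choice of $E$. Moreover there is a constant $c$ such that, for every sequence of unit vectors $f\in\cF(W,d)$ and every nonprincipal ultrafilter $\omega$ on $\mathbb N$,
\[
\lim_\omega\frac1N\log\|R_N\|=qc,\qquad\lim_\omega\frac1N\log|Y(x)\xi|=u_x(\xi)+c\quad(\xi\in\C^q).
\]
The second limit is locally uniform in $x$ outside a finite set.
\end{proposition}

\begin{proof}
All limits are along $\omega$. A sequence $t_N$ is \emph{negligible} if $N^{-1}\log|t_N|\to-\infty$. We use two standard facts about polynomials $P$ of degree $O(N)$ whose norm is at most $e^{O(N)}$ and is not negligible. First, $N^{-1}\log|P|$ converges in $L^1_{\rm loc}$ to a subharmonic function $\Phi$, and $N^{-1}P'/P$ converges in $L^1_{\rm loc}$ to the Cauchy transform of the Riesz measure of $\Phi$. This measure has mass at most $\lim N^{-1}\deg P$. Second, if $P$ vanishes to order $w_jN+O(1)$ at $z_j^N$, then $\Phi\le w_j\log|x-z_j|+O(1)$ near $z_j$. The Riesz measure then has mass at least $w_j$ at $z_j$. Adding a negligible polynomial to $P$ does not change $\Phi$.

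\emph{Step 1: the Wronskian is not negligible.}
Let $T\subset\{1,\dots,q\}$ be maximal such that $\bigwedge_{l\in T}f_l$ is not negligible. By \eqref{wedge}, $V=\Wr(f_l:l\in T)$ is not negligible. Its Riesz measure has total mass at most $|T|\kappa$, and mass at least $\kappa-n_l$ at $z_{p+l}$ for each $l\in T$. This leaves at most $\sum_{l\in T}n_l\le1$ for all other points.

By maximality, every $f_{l'}$ with $0\le l'\le q$ is, up to a negligible error, a combination of the $f_l$, $l\in T$, with coefficients $e^{O(N)}$ or smaller. If $f_{l'}$ is not negligible, neither is one of these coefficients. We can then substitute $f_{l'}$ into $V$, so the Riesz measure also has the masses forced by the zeros of $f_{l'}$. For $l'\ge1$ outside $T$ this gives $\kappa-n_{l'}\le\sum_{l\in T}n_l$, which is false. So these $f_{l'}$ are negligible, and therefore $f_0$ is not. Taking $l'=0$ gives $1\le\sum_{l\in T}n_l$. Hence $T=\{1,\dots,q\}$, and $\gamma=\lim N^{-1}\log\|R_N\|$ is finite.

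\emph{Step 2: the limiting curve is irreducible.}
Take a basis $\xi_1,\dots,\xi_q$ of $\C^q$. Let $g_i=\xi_i\cdot f$, $V_k=\Wr(g_1,\dots,g_k)$ and $V_0=1$. By Step 1 and \eqref{wedge}, none of these is negligible. Let $\Phi_k$ and $C_k$ be the limits of $N^{-1}\log|V_k|$ and $N^{-1}V_k'/V_k$. With $\theta_k=N^{-1}(\log V_k/V_{k-1})'$, the classical factorization
\[
\mathcal D_k=(N^{-1}\partial-\theta_k)\cdots(N^{-1}\partial-\theta_1)\quad\text{satisfies}\quad\mathcal D_kg=N^{-k}\,\frac{\Wr(g_1,\dots,g_k,g)}{V_k}.
\]
For a polynomial $P$ with $O(N)$ zeros $\zeta$ and for $i\ge2$,
\[
|N^{-i}(\log P)^{(i)}|^{3/(2i)}\le C N^{-3/2}\sum_\zeta|x-\zeta|^{-3/2}\longrightarrow0\quad\text{in }L^1_{\rm loc}.
\]
So the coefficients of $\mathcal D_q$, as a polynomial in $N^{-1}\partial$, converge locally in measure to those of
\[
S(x,y)=\prod_{k=1}^q\big(y-C_k(x)+C_{k-1}(x)\big).
\]
The coefficients of $\mathcal D_q$ are rational and bounded at infinity. Their poles have order at most $q$ and lie at zeros of $V_q$. By \eqref{RN}, their degrees are bounded. Hence $S\in\C(x)[y]$, and the convergence is locally uniform outside a finite set. Neither $\mathcal D_q$ nor $S$ depends on the basis.

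The same estimate shows that $\mathcal D_kg_{k+1}/g_{k+1}$ is bounded in measure. Therefore
\[
\Phi_{k+1}\le\Phi_k+\lim N^{-1}\log|g_{k+1}|\le\Phi_k+\kappa\log^+|x|,\qquad\Phi_q=\gamma+\sum_jw_j\log|x-z_j| .
\]
It follows that every $\Phi_k$ is locally bounded away from the $z_j$, and has Riesz mass exactly $k\kappa$. If we choose $\xi_q=v_j$, it also follows that $\Phi_k$ is bounded near $z_j$ for $k<q$.

Now $(x-z)C_k(x)$ tends, in mean on small discs about $z$, to the Riesz mass of $\Phi_k$ at $z$. Likewise $xC_k(x)\to k\kappa$ in mean on large discs. Since $S$ is rational, its roots $y$ behave as follows. At $z_j$, the quantity $(x-z_j)y$ tends to $w_j$ for one root and to $0$ for the others. At any other point $z$, all $(x-z)y$ tend to $0$. At infinity, all $xy$ tend to $\kappa$.

Consider a monic factor of $S$ of degree $k\ge1$. The sum of its roots is a rational function of $x$. The residue theorem gives $\sum_{i\in I}m_i+\sum_{l\in T}(\kappa-n_l)=k\kappa$ for some sets $I,T$. As $\kappa>1$, we get $|T|=k$ and $\sum_Im_i=\sum_Tn_l$. Genericity forces $k=q$. So $S$ is irreducible, and its roots $y_1,\dots,y_q$ are distinct outside a finite set.

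\emph{Step 3: a harmonic family.}
Let $K$ be the ring of sequences with $\lim N^{-1}\log|t_N|<\infty$, modulo negligible sequences. It is a field with non-archimedean absolute value $|t|_K=\exp\lim N^{-1}\log|t_N|$, and it contains $\C$ as the constant sequences. For $\xi\in K^q$ put
\[
U_x(\xi)=\lim N^{-1}\log|Y(x)\xi_N| .
\]
The equations $\mathcal D_qf_l=0$ read $Y'=NA_NY$, where the companion matrices $A_N$ converge outside a finite set. By Lemma \ref{wkb}, locally outside a finite set,
\[
Y(x)=G_N(x)\operatorname{diag}\Big(\exp N\int_{x_0}^xy_i^N\Big)\,B_N .
\]
Here $G_N^{\pm1}$ is bounded, $y_i^N\to y_i$ uniformly, and $B_N$ does not depend on $x$. By Step 1, $(B_N)\in GL_q(K)$. So $U$ is a harmonic family over $K$ with $2\partial\lambda_i=y_i$, and the convergence to it is locally uniform. Its trace is $\Phi_q$.

For the vectors of the bases in \eqref{adm}, the upper bounds required there hold by the degrees and the zeros of the polynomials. These bounds add up to $\tr U_x+O(1)$. Cramer's rule then gives the matching lower bound for every $\xi$. So $U$ is admissible.

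\emph{Step 4: uniqueness.}
Let $L\supset K$ be a valued extension, and let $U'$ be any admissible harmonic family over $L$. We show that $U-U'$ is constant. Let $\eta,\eta'$ be local frames, with $\eta'_k=\sum_iT_{ik}\eta_i$. Then
\[
\delta(x):=\sup_{\xi\neq0}\big(U_x(\xi)-U'_x(\xi)\big)=\max_{i,k}h_{ik}(x),\qquad h_{ik}=\log|T_{ik}|_L+\lambda_i-\lambda'_k .
\]
So $\delta$ is subharmonic outside a finite set. It is bounded by \eqref{adm}, hence constant, and we may assume $\delta=0$. By the maximum principle, each $h_{ik}$ is either identically zero or strictly negative. Call the branch $y_i$ \emph{active} if $h_{ik}\equiv0$ for some $k$. If $c_i(\xi)$ denotes the $i$th coordinate in the frame $\eta$, this means
\begin{equation}\label{active}
\sup_{\xi\neq0}\big(\log|c_i(\xi)|_L+\lambda_i(x)-U'_x(\xi)\big)=0 .
\end{equation}
Condition \eqref{active} does not involve $\eta'$. It does not depend on which frame from Step 3 is used, either. Indeed, form the functions $h_{ik}$ for two such frames of $U$. They are all $\le0$. For $i\ne k$ they are $-\infty$ or nonconstant, because $y_i\ne y_k$, and so they are strictly negative. Hence a branch that is inactive in one frame is inactive in the other.

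The set of active branches is thus nonempty and invariant under analytic continuation. By Step 2 it contains every branch. If $h_{ik}\equiv0$, then $y_i=2\partial\lambda'_k$. Since the $y_i$ are distinct, the vanishing $h_{ik}$ form the graph of a permutation, and all the others are strictly negative. The ultrametric inequality now gives $U=U'$.

\emph{Step 5: independence of the sequence.}
Let $U^1,U^2$ be the families over $K_1,K_2$ that come from two choices of sequence and ultrafilter, possibly the same. Apply Step 4 in the field $L$ of Lemma \ref{amalgam}. It gives $U^1=U^2+\mathrm{const}$ on $L^q$, and in particular on $\C^q$. Since $\|f\|=1$, both families satisfy
\[
0\le\sup_{|x|=t}\max_lU_x(e_l)\le\kappa\log t
\]
for all but finitely many $t>1$. So the constant is zero.

Write $\xi\in K_1^q$ as $\sum_it_i\xi_i$, with $\xi_i\in\C^q$ and with $t_i\in K_1$ orthogonal over $\C$. By Lemma \ref{amalgam},
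\[
U^1_x(\xi)=U^2_x(\xi)=\max_i\big(\log|t_i|_{K_1}+U_x^2(\xi_i)\big).
\]
So for each fixed $x$, any basis of $\C^q$ adapted to the filtration $U_x|_{\C^q}$ puts $U_x$ in the diagonal form \eqref{frame}.

It remains to find one basis of $\C^q$ that works for all $x$ near a given point $x_0$. Take a short segment $[x_-,x_+]$ centered at $x_0$, on which every $\lambda_i-\lambda_k$ with $i\ne k$ is strictly monotone. Two filtrations have a common adapted basis. Let $\xi_k=\sum_iT_{ik}\eta_i\in\C^q$ be one for $x_-$ and $x_+$. The numbers $\log|T_{ik}|_K+\lambda_i(x_\pm)-U_{x_\pm}(\xi_k)$ are all $\le0$. Order the $\xi_k$ so that $\prod_k|T_{kk}|_K\ge|\det T|_K$. Computing the trace in both bases shows that the numbers with $i=k$ vanish at both $x_\pm$. Thus $\log|T_{ik}/T_{kk}|_K+\lambda_i-\lambda_k$ is $\le0$ at $x_\pm$. For $i\neq k$ it is therefore strictly negative near $x_0$. This says that $(\xi_k)$ is a frame near $x_0$.

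So $U$ restricts to an admissible harmonic family over $\C$, which does not depend on the sequence or on $\omega$. Put $c=\gamma/q$ and $u=U-c$. Uniqueness follows from Step 4.
\end{proof}

\subsection{Asymptotics of the Determinant}

A square matrix $J$ may be singular, so we work at positive defect, with
\[
\Theta(W,d)=\tfrac12\log\det JJ^* .
\]
We write $W+1_j$ for $W$ with its $j$th entry increased by one.

\begin{lemma}\label{incr}
There is $r_0=r_0(p,q)$ such that, if $r\ge r_0$, then $J$ is onto for large $N$, and
\[
\Theta(W+1_j,d)-\Theta(W,d)=N(\varphi_j+c)+o(N),\qquad\Theta(W,d+1)-\Theta(W,d)=-Nqc+o(N).
\]
\end{lemma}

\begin{proof}
\emph{Surjectivity.} A relation among the rows of $J$ consists of functionals $\Lambda_j$ on $\Pol_d$, each involving only the first $W_j$ Taylor coefficients at $z_j^N$, with $\sum_{k\le p}\Lambda_k=-\Lambda_{p+l}$ for every $l$. Suppose that $t\ge1$ of $\Lambda_1,\dots,\Lambda_p$ are nonzero. They are independent, by Hermite interpolation, and so are the polynomials $g_k(y)=\Lambda_k((\cdot-y)^d)$. Now $g_k$ vanishes to order $d+1-W_k$ at $z_k^N$, and $\sum_kg_k$ vanishes to order $d+1-W_{p+l}$ at $z_{p+l}^N$. So their Wronskian has at least $t(d+1)+r-(t+q)(t-1)$ zeros. Its degree is at most $t(d+1-t)$. This is impossible for $r>pq$.

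It suffices to prove the two asymptotic formulas along an arbitrary ultrafilter.

\emph{First formula.} The difference is the logarithm of the norm of the functional $\ell$ on $\cF(W,d)$ that gives the Taylor coefficient of order $W_j$ of $v_j\cdot f$ at $z_j^N$. Cauchy's estimate on small circles about $z_j$, together with Proposition \ref{harm}, gives $\log\|\ell\|\le N(\varphi_j+c)+o(N)$.

For the lower bound, let $i_0=s(q-1)$. If $r_0$ is large, we can choose $W'$ of defect $1$, with $W'_j=W_j$ and $W'_k\ge W_k+2i_0$ for $k\ne j$. Take a unit vector $f\in\cF(W',d)$. Its polynomial $R_N$ has degree at most $i_0$. Put $\Pi=\prod_{k\ne j}(x-z_k^N)^{W'_k-q+1}$. Expand the Wronskian along the column $v_j\cdot f$, in a basis of $\C^q$ that contains $v_j$:
\begin{equation}\label{expand}
R_N(x)=(x-z_j^N)^{-(W_j-q+1)}\sum_{i<q}(v_j\cdot f)^{(i)}(x)\,\frac{Q_i(x)}{\Pi(x)} .
\end{equation}
The $Q_i$ are combinations of the minors of $Y$ of size $q-1$, with coefficients $N^{O(1)}$. On a small circle about $z_j$, the smallest jump of $u_x$ is $u_x(v_j)$. So on that circle
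\[
|Q_i|\le\exp N\big(\tr u_x-u_x(v_j)+(q-1)c+o(1)\big).
\]
Shrinking the circle and using \eqref{trace}, we see that each fixed Taylor coefficient of $Q_i/\Pi$ at $z_j^N$ is at most $\exp N((q-1)c-\varphi_j+o(1))$. On the other hand, one of the first $i_0+1$ Taylor coefficients of $R_N$ has modulus $e^{Nqc+o(N)}$. By \eqref{expand}, there is $i\le i_0$ such that the coefficient of order $W_j+i$ of $v_j\cdot f$ has modulus at least $e^{N(\varphi_j+c)+o(N)}$. Set
\[
\tilde f=\partial^i\prod_{k=0}^{i-1}\big((x-z_j^N)\partial-W_j-k\big)f .
\]
The product removes the coefficients of orders $W_j,\dots,W_j+i-1$. The whole operator lowers the order of vanishing at other points by at most $2i$. So $\tilde f\in\cF(W,d)$. Also $\|\tilde f\|\le N^{O(1)}$ and $|\ell(\tilde f)|\ge e^{N(\varphi_j+c)+o(N)}$.

\emph{Second formula.} Fix $x_0\notin E$ with $|x_0|\ne1$. Append the $q$ rows $f\mapsto f(x_0)$ to $J$, acting on $\Pol_{d+1}^q$, and let $\Theta'$ be the resulting value of $\Theta$. Then
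\[
\Theta'=\Theta(W,d+1)+\log\sup|\det(f^1(x_0),\dots,f^q(x_0))|,
\]
where the supremum is over unit vectors $f^i\in\cF(W,d+1)$. By Proposition \ref{harm} on small circles about $x_0$ and the maximum principle, the last term is at most $N(\tr u_{x_0}+qc)+o(N)$. For the reverse bound, increase every $W_j$ by $q-1$, and take a unit vector $f$ in the resulting space. Then $f,f',\dots,f^{(q-1)}$ lie in $\cF(W,d+1)$ and have norms $N^{O(1)}$. By \eqref{RN} they attain the bound, for all but finitely many $x_0$.

Next write $f=f(x_0)+(x-x_0)g$. This change of variables has determinant one and makes the enlarged matrix block triangular. It changes norms on the kernel, whose dimension is bounded, by bounded factors. Hence
\[
\Theta'=\Theta(W,d)+\sum_jW_j\log|z_j^N-x_0|+O(1)=\Theta(W,d)+N\tr u_{x_0}+o(N).
\]
Comparing the two expressions for $\Theta'$ proves the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{atomic}]
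Let $d=\kappa N$, $z_k^N=\alpha_k^N$ and $z^N_{p+l}=-\kappa/\beta_l^N$. Let $J_0$ be the square matrix $J$ with $W_k=M_k$ and $W_{p+l}=d+1-N_l$. For $\zeta=-\kappa/y$ we have $|K_\kappa(x,y)|=|\zeta|^{-d}|x-\zeta|^d$. In the confluent limit, the columns of the determinant become $\binom di(x-z_{p+l}^N)^{d-i}$ with $i<N_l$, up to sign, and the rows become Taylor coefficients at the $z_k^N$. Expanding $f_l$ in powers of $x-z_{p+l}^N$, we obtain
\begin{equation}\label{exact}
|\tau^\kappa(a^N,b^N)|=|\det J_0|\;
\frac{\kappa^{-N(N-1)/2}\prod_l\Big(|z_{p+l}^N|^{-N_l(d-N+1)}\prod_{i<N_l}\binom di\Big)}
{\prod_{k<k'}|z_k^N-z_{k'}^N|^{M_kM_{k'}}\prod_{l<l'}|z_{p+l}^N-z_{p+l'}^N|^{N_lN_{l'}}}.
\end{equation}
By Stirling's formula, the fraction equals $\exp N^2\big(F_\kappa+\frac34-\frac12\sum_jw_j\varphi_j+o(1)\big)$.

Let $W(N)$ be the weights of $J_0$ with $W_1$ lowered by $r_0$. We can pass from $(W(n),\kappa n)$ to $(W(n+1),\kappa n+\kappa)$ in a bounded number of unit steps, keeping the defect at least $r_0$. Lemma \ref{incr} holds for all sequences of points tending to $(z_j)$. So for each $\eta>0$ its errors are at most $\eta n$ for large $n$, uniformly over points in some neighborhood of $(z_j)$. We may therefore sum over $n<N$, with the points held fixed at $z_j^N$. Since $\sum_jw_j=q\kappa$, this gives
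\[
\Theta(W(N),\kappa N)=\frac{N^2}2\Big(\sum_jw_j(\varphi_j+c)-\kappa qc\Big)+o(N^2)=\frac{N^2}2\sum_jw_j\varphi_j+o(N^2).
\]
The $r_0$ omitted rows of $J_0$ have norm $e^{O(N)}$. This proves the upper bound.

For the lower bound, let $f^1,\dots,f^{r_0}$ be an orthonormal basis of $\cF(W(N),\kappa N)$. By Proposition \ref{harm}, $\|f_0\|\ge e^{-O(N)}\|f\|$ on this space. Integrating $|\det(f^i_0(x_k))|^2$ over the torus, we find points $x_1,\dots,x_{r_0}$ on the unit circle, different from the $z_j^N$, at which this determinant has modulus at least $e^{-O(N)}$. Move $r_0$ entries of $a^N$ from $\alpha_1^N$ to these points. This replaces the omitted rows by the functionals $f\mapsto f_0(x_k)$. Formula \eqref{exact} for the new configuration gives the lower bound.
\end{proof}

\section{General Case}\label{s4}

Now let $\mu,\nu$ be arbitrary probability measures supported in $D_{R-1}$, with $R\ge1$. Define
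\[
F^+=\lim_{\eps\to0}\limsup_{N\to\infty}\ \sup\{F_N(a,b):(a,b)\text{ lies in }D_R\text{ and is }\eps\text{-close to }(\mu,\nu)\}.
\]
Define $F^-$ in the same way with $\liminf_N$.

\subsection{Smoothing}

Subharmonicity in each variable shows that $F_N\le F_N^\rho$, and that $F_N^\rho$ increases with $\rho$. The mean of $\log|\cdot-\zeta|$ on the circle of radius $\rho$ about $x$ is $\log\max(|x-\zeta|,\rho)$, which is $\rho^{-1}$-Lipschitz in $x$. We apply Lemma \ref{expsum} to one variable at a time. For configurations in a fixed disc and $\rho\le1$, this gives
\begin{equation}\label{lip}
|F_N^\rho(a,b)-F_N^\rho(a',b')|\le\frac C{\rho N}\sum_i\big(|a_i-a_i'|+|b_i-b_i'|\big).
\end{equation}
Let $(a^N,b^N)$ be any bounded sequence with empirical measures tending to $(\mu,\nu)$. By \eqref{lip}, the upper and lower limits of $F_N^\rho(a^N,b^N)$ do not depend on the sequence, and they are at least $F^+$ and $F^-$ respectively. For a sequence in $D_{R-1}$, $F_N^\rho$ is eventually an average of $F_N$ over configurations in $D_R$ that are $3\rho$-close to $(\mu,\nu)$. Therefore
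\begin{equation}\label{pm}
F^+=\lim_{\rho\to0}\limsup_NF_N^\rho(a^N,b^N),\qquad F^-=\lim_{\rho\to0}\liminf_NF_N^\rho(a^N,b^N).
\end{equation}
In particular $F^\pm$ do not depend on $R$.

\subsection{Change of Kernel}

\begin{lemma}\label{complete}
Let $\kappa\le\infty$ and $n<N$. Any determinant $\det(K_\kappa(a_i,b_j))_{i,j\le n}$ can be extended to size $N$, by adding points on the unit circle, without decreasing its modulus.
\end{lemma}

\begin{proof}
We may assume that the determinant is nonzero. Adding a pair $(x,y)$ multiplies it by a Schur complement, which is $K_\kappa(x,y)$ minus a kernel of rank at most $n$. We have $K_\kappa=\sum_jc_j(xy)^j$, with $c_j\ge1$ for $j<N$. The $c_j$ are the singular values of $K_\kappa$ on $L^2$ of the unit circle with its normalized measure. So the Schur complement has operator norm at least $1$, and hence supremum at least $1$. Now iterate.
\end{proof}

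\begin{proposition}\label{kernel}
Given $\ell\in\R$ and $\eps\in(0,1)$, there are $\eps'>0$ and $\kappa_0$ with the following property. Let $\kappa\ge\kappa_0$ be finite, let $N$ be large, and let $(\sigma,\sigma')$ be $(\kappa,\infty)$ or $(\infty,\kappa)$. Suppose that a configuration in $D_R$ is $\eps'$-close to $(\mu,\nu)$ and has $|\tau^\sigma|\ge e^{\ell N^2}$. Then some configuration in $D_{2R+2}$ is $\eps$-close to $(\mu,\nu)$ and has $|\tau^{\sigma'}|\ge e^{(\ell-\eps)N^2}$.
\end{proposition}

\begin{proof}
On a fixed disc, all minors of $K_\kappa$ and $K_\infty$ are at most $e^{CN^2}$, with $C$ independent of $\kappa$. We first prove a statement about determinants.

\emph{Claim. Suppose that a configuration in $D_{R+1}$ has $|\det K_\sigma|\ge e^{-C_1N^2}$. Then there is a configuration in $D_{2R+2}$, whose empirical measures are within $C_2\kappa^{-1/2}$ of the given ones, at which $|\det K_{\sigma'}|$ is at least $e^{-O(N\log N)}$ times the given value. Here $C_2$ depends only on $C_1$ and $R$.}

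Put $d=\kappa N$. For $\sigma=\kappa$, use the identity
\[
K_\kappa(x,y)=\frac{d!}{d^d}\oint_{|t|=1}K_\infty(tx,y)\,\frac{e^{dt}}{t^{d+1}}\,\frac{\mathrm dt}{2\pi\mathrm i}.
\]
The weight has modulus at most $C\sqrt d\,e^{-d|t-1|^2/2}$. The determinant is linear in each row, so there are $t_1,\dots,t_N$ on the unit circle with
\[
|\det(K_\kappa(a_i,b_j))|\le e^{O(N\log N)}\,e^{-\frac d2\sum_i|t_i-1|^2}\,|\det(K_\infty(t_ia_i,b_j))| .
\]
This forces $\sum_i|t_i-1|^2\le CN/\kappa$, as required.

For $\sigma=\infty$, use
\[
\sum_{j\le d}\frac{(Nxy)^j}{j!}=\frac{d^{d+1}}{d!}\int_0^\infty K_\kappa(x/t,y)\,(te^{-t})^d\,\mathrm dt .
\]
Take $x,y\in D_{R+1}$ and $\kappa$ large. The tail of the exponential series and the part of the integral outside $[\frac12,2]$ are both $O(e^{-c_0d})$, for an absolute constant $c_0>0$. On $[\frac12,2]$ the weight is at most $\sqrt d\,e^{-d(t-1)^2/4}$. So $K_\infty$ is the sum of the integral over $[\frac12,2]$ and a small error. Expand the determinant of this sum in complementary minors. We find a number $k$, sets $I,T$ of size $N-k$, and $t_i\in[\frac12,2]$, such that
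\[
|\det(K_\infty(a_i,b_j))|\le e^{O(N\log N)}\,e^{-c_0dk-\frac d4\sum_{i\in I}(t_i-1)^2}\,|\det(K_\kappa(a_i/t_i,b_j))_{i\in I,j\in T}| .
\]
This forces $k+\sum_i(t_i-1)^2\le CN/\kappa$. Lemma \ref{complete} restores the size $N$, and the claim is proved.

Now let $\rho=\eps/4$. Let $\mu_\rho,\nu_\rho$ be the convolutions of $\mu,\nu$ with the uniform measure on the circle of radius $\rho$. Below, $o(1)$ denotes errors that vanish as $N\to\infty$, and then $\eps'\to0$ and $\kappa\to\infty$. Displace the given configuration by $(\rho\xi,\rho\xi')$. The expectation of $\log|\tau^\sigma|$ does not decrease. The function $z\mapsto\E\log|z+\rho\xi_1-\rho\xi_2|$ is continuous, so
\[
N^{-2}\,\E\log|\det K_\sigma|\ge\ell+\tfrac12\Sigma(\mu_\rho)+\tfrac12\Sigma(\nu_\rho)-o(1).
\]
With probability tending to one, the displaced configuration is $2\eps'$-close to $(\mu_\rho,\nu_\rho)$. Since $N^{-2}\log|\det K_\sigma|$ is bounded above, one such configuration satisfies the same lower bound. Apply the claim to it. Then divide by the two Vandermonde determinants, using \eqref{usc} for $\mu_\rho$ and $\nu_\rho$. We obtain $N^{-2}\log|\tau^{\sigma'}|\ge\ell-o(1)$ at a configuration that is $(2\rho+o(1))$-close to $(\mu,\nu)$.
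\end{proof}

\subsection{Reduction to Atoms}

Fix $R'\ge2R+3$. Let $G$ be the upper limit of $F_\kappa(\mu',\nu')$ as $\kappa\to\infty$ and $(\mu',\nu')\to(\mu,\nu)$, through generic pairs supported in $D_{R'}$.

\begin{theorem}\label{general}
$F^+=F^-=G$.
\end{theorem}

\begin{proof}
\emph{Proof that $G\le F^-$.} Let $\ell<G$ and $\eps\in(0,1)$. There are generic pairs arbitrarily close to $(\mu,\nu)$, with arbitrarily large $\kappa$, such that $F_\kappa>\ell$. For such a pair and \emph{all} large $N$, Theorem \ref{atomic} gives a nearby configuration with $|\tau^\kappa|\ge e^{(\ell+3/4)N^2}$. Proposition \ref{kernel}, with $R'$ in place of $R$, turns it into an $\eps$-close configuration with $F_N\ge\ell-\eps-o(1)$. So $F^-\ge\ell$.

\emph{Proof that $F^+\le G$.} Let $\ell<F^+$ and $\eps\in(0,1)$, and fix any sufficiently large $\kappa$. By Proposition \ref{kernel}, for infinitely many $N$ there is an $\eps$-close configuration in $D_{2R+2}$ with
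\[
N^{-2}\log|\tau^\kappa|\ge\ell+\tfrac34-\eps .
\]
Pass to a subsequence along which its empirical measures converge. Put $\delta=\eps^2/\kappa$. Choose a generic pair in $D_{2R+2}$ within distance $\delta\eps/\kappa$ of the limit. Discretize it to reference configurations with multiplicities $m_kN+O(1)$ and $n_lN+O(1)$.

The function $\tau^\kappa$ is a polynomial of degree at most $d=\kappa N$ in each variable. So the mean of $\log|\tau^\kappa|$ over circles of radius $\delta$ is $(d/\delta)$-Lipschitz in each center. It is also at least the value at the centers. Hence, at a cost of $2\eps$ in $N^{-2}\log|\tau^\kappa|$, we may assume that every entry is at distance $\delta$ from its reference atom.

We now merge the clusters one at a time. Consider a cluster $x_1,\dots,x_m$ of entries of $a$, and fix all other entries. We have $\tau^\kappa=\det(h_j(a_i))/\Delta(a)$, where the $h_j\in\Pol_d$ are the divided differences of $K_\kappa(x,\cdot)$ at $b$. Let $P$ be the monic polynomial whose zeros are the other $N-m$ entries of $a$. After column operations, $m$ of the $h_j$ have the form $Pg_j$. Then $\tau^\kappa$ is a constant multiple of $T=\det(g_j(x_i))/\Delta(x)$.

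Apply Lemma \ref{wr}, with the origin at the reference atom and with $\rho=\eps$. Schur polynomials have nonnegative coefficients. So the geometric mean $\mathcal M$ of $|T(x,\dots,x)|$ on the circle of radius $\eps$ satisfies
\[
\mathcal M\ge2^{-d-1}e^{-\eps mN}\,|T(x_1,\dots,x_m)| .
\]
The maximum of $|T(x,\dots,x)|$ on this circle is at most $2^{md}\mathcal M$. So even after removing a proportion $\theta\le\frac12$ of the circle, some remaining point has $|T(x,\dots,x)|\ge2^{-2\theta md}\mathcal M$. Take $\theta=\eps/(2\kappa)$. We can then move the whole cluster to a single point that stays at a distance independent of $N$ from $0$ and from the points already chosen. The loss is a factor $e^{-2\eps mN-O(N)}$. Clusters of $b$ are treated in the same way.

After a bounded number of steps the configuration is atomic, and $N^{-2}\log|\tau^\kappa|\ge\ell+\frac34-7\eps-o(1)$. Along a further subsequence its atoms converge. The limit is a generic pair $(\mu',\nu')$ in $D_{R'}$, within distance $4\eps$ of $(\mu,\nu)$. Theorem \ref{atomic} gives $F_\kappa(\mu',\nu')\ge\ell-7\eps$. So $G\ge\ell$.
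\end{proof}

\begin{proof}[Proof of the main theorem]
Put $F(\mu,\nu)=G$. Parts (i) and (iii) follow from Theorem \ref{general}, from \eqref{pm}, and from $F_N\le F_N^\rho$.

For (ii), let $\varpi$ be a common modulus of continuity of the two logarithmic potentials on $\C$. For every $\zeta\in\C$,
\[
\int\big(\log\max(|x-\zeta|,\rho)-\log|x-\zeta|\big)\,d\mu(x)\le\varpi(\rho),
\]
and the same holds for $\nu$. Displacing one variable at a time and using Lemma \ref{expsum}, we get $\E F_N\ge\E F_N^\rho-C\varpi(\rho)$. Since $F_N(0,0)=0$, \eqref{lip} gives $F_N^\rho\ge-C/\rho$. So $\E F_N$ is bounded below.

The empirical measures converge almost surely. By (i) and Fatou's lemma, $\liminf_N\E F_N\ge F(\mu,\nu)$. On the other hand $F_N\le R^2$, and $\limsup_NF_N\le F(\mu,\nu)$ almost surely. Together these facts show that $F(\mu,\nu)$ is finite, and that $F_N\to F(\mu,\nu)$ in $L^1$.
\end{proof}

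\section{Oscillatory Integral}\label{s5}

Let $\mu,\nu$ be compactly supported probability measures on $\R$ with bounded densities. Write $\mathrm it\mu$ for the image of $\mu$ under $x\mapsto\mathrm itx$. Since $\mu(I)+\nu(J)-1\le\mu(I)\nu(J)$, the number $t_c$ in \eqref{tc} is finite. It is clearly positive.

\begin{theorem}\label{osc}
For every $t>0$,
\[
F(\mathrm it\mu,\nu)\le-\tfrac12\big(\log t+\Sigma(\mu)+\Sigma(\nu)\big)-\tfrac34 ,
\]
with equality if and only if $t\ge t_c$. In particular, $t\mapsto F(\mathrm it\mu,\nu)$ is not real analytic at $t_c$.
\end{theorem}

For example, $t_c=2\pi$ when $\mu$ and $\nu$ are uniform on $[0,1]$. The condition $t\ge t_c$ is an exclusion principle: a set $I\times J$ in phase space holds about $tN|I||J|/2\pi$ states. This way of counting goes back to Landau \cite{La}.

\begin{proof}
Let the $a_i,b_j$ be independent with laws $\mu,\nu$, and let $M=(e^{\mathrm itNa_ib_j})$. By the law of large numbers for $U$-statistics, $N^{-2}\log|\Delta(a)|\to\frac12\Sigma(\mu)$ in probability, and similarly for $b$. By part (ii) of the main theorem, the left side minus the right side of the asserted inequality is the limit in probability of $N^{-2}\log|\det M|$. Hadamard's bound $|\det M|\le N^{N/2}$ proves the inequality.

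\emph{The case $t<t_c$.} Choose $I,J$ and $\eta>0$ with $\mu(I)+\nu(J)-1>t|I||J|/2\pi+3\eta$. Let $I'\subset I$ and $J'\subset J$ be component intervals. Let $\chi$ be the indicator of the $\delta$-neighborhood of $I'$, convolved with a Gaussian of variance $1/N$. Periodize $x\mapsto\chi(x)e^{\mathrm itNxy}$ with period $h=|I'|+2\delta$. On $I'$ the result differs from $e^{\mathrm itNxy}$ by $O(e^{-c_1N})$, for some $c_1>0$.

Its Fourier series runs over the frequencies $tN\theta$ with $\theta\in\frac{2\pi}{tNh}\mathbb Z$, and the coefficients are at most $e^{-t^2N(\theta-y)^2/2}$. For $y\in J'$, keep only the terms with $\theta$ within $\delta$ of $J'$. For small $\delta$, this approximates $e^{\mathrm itNxy}$ on $I\times J$, with exponentially small error, by a kernel of rank at most $(t|I||J|/2\pi+\eta)N$.

There are $(2-\mu(I)-\nu(J)+o(1))N$ rows and columns with $a_i\notin I$ or $b_j\notin J$. So $M$ is exponentially close to a matrix of rank at most $(1-\eta)N$. Its remaining singular values are at most $N$. Hence $|\det M|\le e^{-c_2N^2}$ for some $c_2>0$, and the inequality is strict.

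\emph{The case $t\ge t_c$.} Cover the two supports by disjoint intervals $I_k$ and $J_l$ of length $\eps$. By the max-flow min-cut theorem, there are numbers $0\le\pi_{kl}\le t\eps^2/2\pi$ with row sums $\mu(I_k)$ and column sums $\nu(J_l)$. Let $\mathcal U$ be the unitary operator on $L^2(\R)$ with kernel $\sqrt{tN/2\pi}\,e^{\mathrm itNxy}$. The functions
\[
\psi_{k,\theta}(x)=\eps^{-1/2}\,\mathbf 1_{I_k}(x)\,e^{-\mathrm itN\theta x},\qquad\theta\in\tfrac{2\pi}{tN\eps}\mathbb Z,
\]
are orthonormal, and $|\mathcal U\psi_{k,\theta}(y)|^2\le C/(N(y-\theta)^2)$.

For each $(k,l)$ choose $\pi_{kl}N-O(\sqrt N)$ values $\theta\in J_l$, and at most $\pi_{kl}N$ of them, at distance at least $N^{-1/2}$ from the ends of $J_l$. List the resulting functions as $\psi_1,\dots,\psi_n$. Let $\hat\psi_i$ be $\mathcal U\psi_i$ cut off to the corresponding $J_l$. Then $\sum_i\|\hat\psi_i-\mathcal U\psi_i\|^2=O(\sqrt N)$. So all but $O(\sqrt N)$ singular values of the matrix $(\langle\mathcal U\psi_i,\hat\psi_j\rangle)$ exceed $\frac12$. It therefore has a minor of size $n'=N-O(\sqrt N)$ and of modulus at least $e^{-O(N)}$. By the Cauchy--Binet formula, this minor equals
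\[
\frac{(tN/2\pi)^{n'/2}}{(n'!)^2}\iint\det(\psi_i(a_k))\,\det(e^{\mathrm itNa_kb_l})\,\overline{\det(\hat\psi_j(b_l))}\,da\,db .
\]
So there is a point at which the middle determinant has modulus at least $e^{-O(N\log N)}$ and the outer two are nonzero. The latter condition forces each $I_k$ to contain $\mu(I_k)N-O(\sqrt N)$ entries of $a$, and each $J_l$ to contain $\nu(J_l)N-O(\sqrt N)$ entries of $b$.

Extend $(\mathrm ita,b)$ to size $N$ by Lemma \ref{complete}. The resulting configuration is $O(\eps)$-close to $(\mathrm it\mu,\nu)$. Now \eqref{hciz}, \eqref{usc} and the definition of $F^-$ give the reverse inequality.
\end{proof}

\appendix
\section{Auxiliary Lemmas}

The first lemma is a form of the growth estimates of Tur\'an and Tijdeman for exponential sums \cite{Ti}.

\begin{lemma}\label{expsum}
Let $R\ge1$. Fix all entries of $(a,b)$ but one in $D_R$, and let $g(x)$ be $I_N$ as a function of the remaining entry. Unless $g\equiv0$, on $D_{2R}$ we have
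\[
\log|g(x)|=\sum_{i=1}^n\log|x-\zeta_i|+h(x),
\]
where $n\le CN$, $h$ is harmonic, and $|\nabla h|\le CN$. The constant $C$ depends only on $R$.
\end{lemma}

\begin{proof}
Say the variable is $a_1$. By \eqref{hciz} and continuity, $f=g\prod_{i\ge2}(x-a_i)$ is annihilated by $\prod_j(\partial-Nb_j)$. Newton's interpolation formula gives $f(x)=\sum_{k<N}c_kE_k(x)$. Here $c_k=\prod_{j\le k}(\partial-Nb_j)f(0)$, and $E_k(x)$ is the divided difference of $y\mapsto e^{xy}$ at $Nb_1,\dots,Nb_{k+1}$. We have
\[
|E_k(x)|\le\frac{|x|^ke^{NR|x|}}{k!},\qquad|c_k|\le k!\,e^{NR}\sup_{D_1}|f| ,
\]
the second bound by Cauchy's estimate. Hence $\sup_{D_{8R}}|g|\le e^{CN}|g(x_0)|$ for some $x_0\in D_1$. By Jensen's formula, $g$ has at most $CN$ zeros in $D_{4R}$. Take these as the $\zeta_i$. The maximum principle gives $h\le h(x_0)+CN$ on $D_{4R}$, and Harnack's inequality bounds the gradient.
\end{proof}

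The second lemma is a local version of Levinson's theorem.

\begin{lemma}\label{wkb}
Let $A_N\to A$ uniformly near $x_0$, where these are holomorphic matrix functions and $A(x_0)$ has distinct eigenvalues. Let $y_i^N(x)$ be the eigenvalues of $A_N(x)$. Then, on a fixed smaller disc and for large $N$, the equation $Y'=NA_NY$ has a solution $G_N(x)\operatorname{diag}(\exp N\int_{x_0}^xy_i^N)$ with $G_N^{\pm1}$ uniformly bounded.
\end{lemma}

\begin{proof}
Diagonalizing $A_N$ holomorphically turns the equation into $Z'=(N\operatorname{diag}(y_k^N)+E_N)Z$, with $E_N$ bounded. Fix $i$, and put $\phi_k(x)=\int_{x_0}^x(y_k^N-y_i^N)$. For $k\ne i$ and small $\delta$, the function $\phi_k$ maps the disc of radius $\delta$ about $x_0$ conformally onto a convex set. Let $x_k$ be the point of this disc where $\operatorname{Re}\phi_k$ is largest, and let $x_i=x_0$. Every point of the disc can be reached from $x_k$ by a path of length $O(\delta)$ along which $\operatorname{Re}\phi_k$ does not increase. So the integral operator in
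\[
\zeta_k(x)=\delta_{ki}+\int_{x_k}^xe^{N(\phi_k(x)-\phi_k(t))}(E_N\zeta)_k(t)\,dt
\]
has norm $O(\delta)$ on bounded holomorphic functions. The solution satisfies $\zeta=e_i+O(\delta)$, and $\zeta\exp(N\int_{x_0}^xy_i^N)$ solves the differential equation. Use these $q$ solutions as columns.
\end{proof}

The last lemma is a simple case of a known property of algebraically closed valued fields \cite{Po}. Elements $t_i$ of a valued field containing $\C$ are \emph{orthogonal} if $|\sum_ic_it_i|=\max\{|t_i|:c_i\ne0\}$ for all $c_i\in\C$, not all zero. The absolute value filters each finite dimensional complex subspace, and any adapted basis is orthogonal.

\begin{lemma}\label{amalgam}
Let $K_1,K_2\supset\C$ be non-archimedean valued fields whose absolute values are trivial on $\C$. They embed isometrically over $\C$ in a valued field $L$, in such a way that $|\sum_it_it'_i|_L=\max_i|t_i||t'_i|$ whenever the $t_i\in K_1$ are orthogonal and $t'_i\in K_2$.
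\end{lemma}

\begin{proof}
Give $K_1\otimes_\C K_2$ the tensor product of the two filtrations by absolute value. Computing in orthogonal bases shows that the resulting norm satisfies the stated formula, and that the associated graded ring is $\operatorname{gr}K_1\otimes_\C\operatorname{gr}K_2$. A tensor product of integral domains over an algebraically closed field is an integral domain. So the norm is multiplicative, and it extends to the field of fractions $L$.
\end{proof}

\end{document}
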